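# Uniqueness in law for stochastic heat and rough Volterra equations with continuous noise coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak existence and uniqueness in law for the stochastic heat equation on the line driven by space-time white noise, and for stochastic Volterra equations with fractional kernel of any Hurst index in $(0,\frac12)$. The noise coefficient need only be continuous, and it may vanish at the boundary of the state interval. The proof compares two arbitrary solutions in the directionally convex order, after rescaling one of them so that its noise is strictly stronger.

## 1. Introduction

### 1.1 The result

We treat two equations together:

$$\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\sigma(u)\dot W,\qquad x\in\mathbb R, \tag{Heat}$$

$$u(t)=u_0+\int_0^t\frac{(t-s)^{a-1}}{\Gamma(a)}\big(b(s,u(s))\,ds+\sigma(u(s))\,dW_s\big),\qquad \tfrac12<a<1. \tag{Volterra}$$

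The common notation is as follows.

- For (Heat), $S=\mathbb R$ with Lebesgue measure, $K(t,x)=p_t(x)$ is the heat kernel, $Ju_0(t,\cdot)=p_t*u_0$, $a=1$ and $H=\frac14$.
- For (Volterra), $S=\{0\}$ with unit mass, $K(t)=t^{a-1}/\Gamma(a)$, $Ju_0=u_0$ and $H=a-\frac12$.

In both cases $W$ is white noise on $\mathbb D=[0,\infty)\times S$, and $K=0$ for $t\le0$. Put

$$\mathcal K[\beta,\xi](z)=\int_{\mathbb D}K(z-\zeta)\big(\beta(\zeta)\,d\zeta+\xi(\zeta)\,W(d\zeta)\big).$$

Both equations then read

$$u=Ju_0+\mathcal K[b(\cdot,u),\sigma(u)]. \tag{1}$$

Let $I\subseteq\mathbb R$ be a closed interval with nonempty interior. We assume:

**(S)** The function $\sigma:I\to[0,\infty)$ is continuous, has at most linear growth, and is positive on the interior of $I$. At each finite endpoint $e$ of $I$, $\sigma(e)=0$ and

$$\limsup_{y\to e}\ \max_{x\text{ between }e\text{ and }y}\frac{\sigma(x)}{\sigma(y)}\le1. \tag{2}$$

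**(B)** The function $b:\mathbb D\times I\to\mathbb R$ is continuous and $|b(z,y)|\le C(1+|y|)$. For some $L\ge0$, $b(z,y)-b(z,y')\le L(y-y')$ whenever $y>y'$. At finite endpoints, $b(z,\min I)\ge0$ and $b(z,\max I)\le0$.

Condition (2) holds if, near $e$, $\sigma$ is a monotone function times a strictly positive continuous function. It is void when $I=\mathbb R$.

Let $C_{\rm tem}$ be the space of continuous $f$ on $S$ with $\sup_xe^{-\lambda|x|}|f(x)|<\infty$ for all $\lambda>0$. A *solution* is an adapted field with paths in $C([0,\infty),C_{\rm tem})$ that satisfies (1). It may be defined on any filtered probability space satisfying the usual conditions and carrying a white noise relative to its filtration.

**Theorem.** *Assume (S) and (B), and let $u_0\in C_{\rm tem}$ take values in $I$. Then each of (Heat) and (Volterra) has an $I$-valued solution, and all its $I$-valued solutions have the same law.*

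For example, let $g$ be continuous and strictly positive, and let $\gamma,\gamma'>0$. Subject only to linear growth, the theorem covers

- $\sigma=g$ on $\mathbb R$;
- $\sigma(y)=y^\gamma g(y)$ on $[0,\infty)$;
- $\sigma(y)=y^\gamma(1-y)^{\gamma'}g(y)$ on $[0,1]$.

### 1.2 Previous results

**Heat equation.** Pathwise uniqueness holds when $\sigma$ is Hölder of order greater than $\frac34$ (Mytnik–Perkins [MP]) or equal to $\frac34$ (Li–Xiong–Yang [LXY1]). For uniformly nondegenerate $\sigma$ on the torus, Han [Han] recently proved uniqueness in law for every positive Hölder exponent.

For degenerate coefficients, duality gives uniqueness in law for $\sqrt u$, for $\sqrt{u(1-u)}$, and for $u^\gamma$ with $\frac12<\gamma<1$ (Mytnik [My]). Density-dependent branching was a long-standing problem; see [JXY]. Li, Xiong and Yang [LXY2] recently treated a class of coefficients $\sqrt{uG(x,u)}$. Li and Sun [LS, §1.3] also report recent work of Mytnik and Weinberger on uniqueness in law for nonnegative heat equations.

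**Volterra equation.** Mytnik and Salisbury [MS] proved pathwise uniqueness for Hölder exponents above $1/(2a)$; see also [PS]. Uniqueness in law is known for affine and Jacobi-type coefficients [MS, ALP, ACPPS]. Hamaguchi [Ham] proved it for nondegenerate $\sigma$, under a condition tying its modulus of continuity to the singularity of the kernel.

**Negative results.** Pathwise uniqueness fails within our class, both for (Heat) [BMP, LS] and for (Volterra) [Hu, Ne, XZ]. Interior zeros of $\sigma$ cannot be allowed in general: uniqueness in law fails for signed solutions of (Heat) with $\sigma(y)=|y|^\gamma$, $\gamma<\frac34$ [MMP].

### 1.3 What is new

1. For nondegenerate noise, **no modulus of continuity is required**, for either equation. This is an analogue of the Stroock–Varadhan theorem. It removes the regularity hypotheses on $\sigma$ in [Han] and [Ham].
2. For (Volterra), we obtain uniqueness in law for general boundary-degenerate coefficients. This includes the **rough CEV equation** $\sigma(y)=y^\gamma$ for all $\gamma\in(0,1)$ and $H\in(0,\frac12)$, and the rough Heston variance equation with nonlinear drift.
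3. For (Heat), one criterion covers general boundary degeneracies on half-lines and bounded intervals, with nonlinear drift. It includes $u^\gamma$ with $\gamma<\frac12$, with or without immigration, and $(u(1-u))^\gamma$ for every $\gamma>0$.

The half-line case of item 3 may overlap with [LXY2] and with the work of Mytnik and Weinberger. I have not been able to compare hypotheses with those works, and I claim no priority for cases they cover.

The proof uses exact scaling. It does not cover the torus and the measurable drifts of [Han], the general kernels of [Ham], or $x$-dependent $\sigma$.

### 1.4 Method and credit

For (Volterra) we draw on an idea of Mytnik and Salisbury [MS]. The fractional kernel is the return density of a Markov process, so (Volterra) lifts to a heat-type equation with local noise. They prove uniqueness in law for $\sigma(y)=\sqrt y$ by testing this lift against an exponential solution of the backward equation.

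We use a discrete version of the lift, and for both equations we test against a directionally convex solution of a backward recursion. Positivity of the lift makes this convexity propagate. The result is a comparison between arbitrary solutions whose noise coefficients are *strictly* ordered. Speeding up time by a factor $\theta>1$ multiplies the noise by $\theta^H$, which supplies the strict order. Letting $\theta\downarrow1$ shows that each solution dominates every other.

Convex comparison of diffusions goes back to Hajek [Haj]. Preservation of directional convexity for interacting diffusions is due to Cox, Fleischmann and Greven [CFG], and was applied to Lipschitz SPDEs in [JKM]. Convex ordering for Volterra equations is studied in [JP].

## 2. Standard facts

Call a predictable field $\xi$ *tempered* if

$$\sup_{t\le T,\ x\in S}e^{-\lambda|x|}\|\xi(t,x)\|_{L^p(\Omega)}<\infty\qquad\text{for all }T,\lambda>0\text{ and }p<\infty.$$

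An *Itô field* is a field $v=Jv_0+\mathcal K[\beta,\xi]$ with deterministic $v_0\in C_{\rm tem}$ and tempered $\beta,\xi$.

We use three facts from the standard existence theory; see [Sh, §§2, 6], [MPS, Appendix] and [ALP, §3 and Appendix A].

**(F1)** If $\beta,\xi$ are tempered, so is $\mathcal K[\beta,\xi]$. It has a version with paths in $C([0,\infty),C_{\rm tem})$, whose $H/2$-Hölder norm on each compact set has all moments. Every solution of (1) with coefficients of linear growth is tempered, and hence is an Itô field.

**(F2)** Let $F(z,y,\omega)$ and $\Sigma(z,y,\omega)$ be predictable and Lipschitz in $y$ with a deterministic constant. Suppose $|F|+|\Sigma|\le C|y|+\vartheta(z)$ with $\vartheta$ tempered. Then $v=Jv_0+\mathcal K[F(\cdot,v),\Sigma(\cdot,v)]$ has a unique tempered solution. Its moment bounds depend only on $C$, $v_0$ and the bounds for $\vartheta$.

**(F3)** Let $v_k=Ju_0+\mathcal K[\beta_k,\xi_k]$, with $\beta_k,\xi_k$ tempered uniformly in $k$. Then the laws of the $v_k$ are tight. Suppose also that $b,\sigma$ are continuous with linear growth and that, for every $z$,

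$$\mathbb E|\beta_k(z)-b(z,v_k(z))|+\mathbb E|\xi_k(z)-\sigma(v_k(z))|\to0 .$$

Then every limit point is the law of a real-valued solution of (1).

Facts (F1) and (F2) follow from the Burkholder–Davis–Gundy (BDG) inequality, Kolmogorov's criterion, Gronwall's lemma and Picard iteration. In (F3), the convolution of the two error terms tends to zero in $L^2$ at each point, by dominated convergence. The rest is the usual weak existence argument.

## 3. A discrete lift

Fix $T>0$ and $R\ge1$, and let $B_R=[0,T]\times(S\cap[-R-1,R+1])$. Let $h=T/m$ be small, and put $t_n=nh$ and $\kappa=h^a$.

We define a random walk $(Z_k)$ that moves backwards in time, with transition matrix $P$.

- **(Heat).** Put $\ell=\sqrt{2h}$. The nodes are $h\mathbb Z\times\ell\mathbb Z$. From $(t_n,x)$ the walk moves to $(t_{n-1},x)$ with probability $\frac12$, and to each of $(t_{n-1},x\pm\ell)$ with probability $\frac14$. The cell of $z=(t_n,x)$ is $Q_z=(t_{n-1},t_n]\times[x-\frac\ell2,x+\frac\ell2)$.
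- **(Volterra).** Put $\ell=1$. The nodes are $h\mathbb Z\times\{0\}$. The walk moves from $t_n$ to $t_{n-j}$ with probability $\pi_j$, where $\sum_{j\ge1}\pi_js^j=1-(1-s)^a$. These numbers are positive and sum to one. The cell of $z=(t_n,0)$ is $Q_z=(t_{n-1},t_n]\times\{0\}$.

Each cell has measure $h\ell$. Let $\mathcal N_n$ be the set of nodes $(t_n,x)$ with $|x|\le R$, and let $\mathcal N=\mathcal N_1\cup\dots\cup\mathcal N_m$. Let $\partial\mathcal N$ be the set of nodes with $1\le n\le m$ and $R<|x|\le R+\ell$. It is empty for (Volterra).

Let $\nu$ be the first step at which the walk is outside $\mathcal N$. At that step it is either in $\partial\mathcal N$ or at a time $\le0$. For $(t,x)\in\mathcal N$, Doob's inequality and $\cosh^2\ell\le e^{\ell^2}$ give

$$\mathbf P_{(t,x)}(Z_\nu\in\partial\mathcal N)\le2e^{2|x|+2T-2R}. \tag{3}$$

Let $v=Jv_0+\mathcal K[\beta,\xi]$ be an Itô field. For $z=(t_n,x)$ with $n\ge1$, and $s\in[t_{n-1},t_n]$, set

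$$\beta_z=\frac1{h\ell}\int_{Q_z}\beta\,d\zeta,\qquad M_z(s)=\frac{\kappa}{h\ell}\int_{Q_z\cap\{t\le s\}}\xi\,dW .$$

The martingales $M_z$ of one time layer are orthogonal, and

$$d\langle M_z\rangle_s=c^2\,\overline{\xi^2}_z(s)\,ds,\qquad c=\frac{\kappa}{h\sqrt\ell}. \tag{4}$$

Here $\overline{\xi^2}_z(s)$ is the spatial average of $\xi(s,\cdot)^2$ over the cell. Note that $c\sqrt h\le h^H$.

Put $Y_{(t,x)}=v_0(x)$ at nodes with $t\le0$. At all other nodes define recursively

$$X_z=\sum_wP(z,w)Y_w,\qquad Y_z=X_z+\kappa\beta_z+M_z(t_n). \tag{5}$$

This scheme is linear in the given fields $\beta$ and $\xi$. Its convergence therefore needs no uniqueness statement. Define

$$\Delta_h=\max_{z\in\mathcal N\cup\partial\mathcal N}\Big(\sup_{\overline Q_z}|Y_z-v|+\sup_{\overline Q_z}|X_z-v|+\sup_s|M_z(s)|\Big).$$

**Lemma 1.** *As $h\to0$, $\|\Delta_h\|_2\to0$. Moreover $\mathbb P(\Delta_h\ge\eta)=O(h^k)$ for all $\eta,k>0$.*

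*Proof.* Solving (5) gives

$$Y_z=J_hv_0(z)+\int K_h(z,\zeta)\big(\beta\,d\zeta+\xi\,W(d\zeta)\big),$$

where $K_h(z,\zeta)=\frac\kappa{h\ell}\sum_{k\ge0}P^k(z,w)$ for $\zeta\in Q_w$. The term $J_hv_0(z)$ is the mean of $v_0$ at the walk's position when its time first becomes nonpositive.

We have $J_hv_0-Jv_0\to0$ uniformly over the nodes in $B_R$. For (Volterra) the difference is zero. For (Heat) this follows from the central limit theorem and the bounded exponential moments of the walk.

We claim that, uniformly over these nodes,

$$\int|K_h(z,\zeta)-K(z-\zeta)|^2e^{4|y|}\,d\zeta\le Ch^H,\qquad\zeta=(s,y). \tag{6}$$

Write $z=(t,x)$ and split the integral into the slabs $t-s\in[kh,(k+1)h)$. The slab $k=0$ contributes $O(h^{2H})$, as one sees by integrating $K_h^2$ and $K^2$ separately.

For (Volterra), the Green function has generating function $(1-s)^{-a}$. On slab $k\ge1$ we therefore have

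$$K_h=h^{a-1}\frac{\Gamma(k+a)}{\Gamma(a)\,k!},\qquad |K_h-K|\le Ch^{a-1}k^{a-2}.$$

These slabs contribute $O(h^{2H})$ in total.

For (Heat), the local limit theorem [LL, Theorem 2.1.1] says that the $k$-step probability of displacement $j\ell$ is $(\pi k)^{-1/2}e^{-j^2/k}+O(k^{-3/2})$, uniformly in $j$. The main term equals $\ell p_{kh}(j\ell)$. Since $|\partial_xp_t|\le C/t$ and $|\partial_tp_t|\le Ct^{-3/2}$, we get $|K_h-K|\le C/(\ell k)$ on slab $k\ge1$. Also $\int(K_h+K)e^{4|y|}dy\le C$. These slabs thus contribute at most $\sum_{k\le m}Ch/(\ell k)\le C\sqrt h\log(1/h)$. This proves (6).

By (6), the BDG inequality, and Cauchy–Schwarz for the drift term,

$$\|(Y_z-J_hv_0(z))-(v(z)-Jv_0(z))\|_p\le C_ph^{H/2}.$$

The same bound holds for $\kappa\beta_z$ and for $\sup_s|M_z(s)|$. By (F1), it also holds for the oscillation of $v-Jv_0$ on a cell.

There are $O(h^{-3/2})$ nodes. Hence $\Delta_h\le d_h+\Delta_h'$, where $d_h\to0$ is deterministic and $\|\Delta'_h\|_p\le C_ph^{H/4}$ for all large $p$. Both assertions follow. ∎

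**Lemma 2.** *Let $v$ be an Itô field with $v_0\ge0$. If $\xi=0$ and $\beta\ge0$ on $\{v<0\}$, then $v\ge0$ almost surely.*

*Proof.* Work on $\{\Delta_h<\eta\}$, and let $z\in\mathcal N$. If $Y_z<-\eta$, then $v<0$ on $Q_z$. In that case $\beta_z\ge0$ and $\langle M_z\rangle=0$, so $Y_z\ge X_z$ almost surely. In every case, therefore,

$$(Y_z+\eta)^-\le\sum_wP(z,w)(Y_w+\eta)^- .$$

Iterate this until the walk leaves $\mathcal N$. Nodes with time $\le0$ contribute nothing. By (3), for $z=(t,x)$,

$$\mathbb E[(Y_z+\eta)^-;\Delta_h<\eta]\le2e^{2|x|+2T-2R}\Big(\sup_{B_R}\mathbb E|v|+\mathbb E\Delta_h\Big).$$

Let $h\to0$, with $z$ tending to a given point. Then let $R\to\infty$, using $\sup_{B_R}\mathbb E|v|\le Ce^R$. Finally let $\eta\to0$. ∎

## 4. Comparison of Itô fields

Let $\mathcal C$ be the class of smooth functions $f$, in any finite number of variables, such that all derivatives of order at least one are bounded and

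$$\partial_i\partial_jf\ge0\quad\text{for all }i,j\text{, including }i=j .$$

These are smooth directionally convex functions. The class is closed under sums, and under composition with affine maps whose linear part has nonnegative entries.

**Lemma 3.** *Let $r\in C_c^\infty(\mathbb R)$. Let $\Pi_s$ be the semigroup under which the coordinates in a set $E$ follow independent diffusions $dy=r(y)\,dB$, while the other coordinates stay fixed. If $f\in\mathcal C$, then $\Pi_sf\in\mathcal C$ and $\|\partial_i\Pi_sf\|_\infty\le\|\partial_if\|_\infty$ for all $i$. Moreover*

$$\partial_s\Pi_sf=\tfrac12\sum_{i\in E}r(y_i)^2\partial_i^2\Pi_sf,\qquad|\Pi_sf-f|\le\|r\|_\infty\sqrt s\sum_{i\in E}\|\partial_if\|_\infty .$$

*Proof.* Smoothness, boundedness of derivatives and the backward equation are standard for smooth stochastic flows. The last inequality follows from the Itô isometry.

For the remaining claims it suffices to take $E=\{1\}$. The derivative of the one-dimensional flow is a positive exponential martingale of mean one. Differentiating under the expectation gives the gradient bounds, and also $\partial_i\partial_j\Pi_sf\ge0$ for $(i,j)\ne(1,1)$.

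Finally, $w=\partial_1^2\Pi_sf$ is a bounded solution of

$$\partial_sw=\tfrac12r^2\partial_1^2w+(r^2)'\partial_1w+\tfrac12(r^2)''w$$

with nonnegative initial value. By the Feynman–Kac formula, $w\ge0$. ∎

Call a drift $b:\mathbb D\times\mathbb R\to\mathbb R$ *regular* if

- it is continuous, and smooth in $y$;
- $b$ and each of its $y$-derivatives are bounded;
- $\partial_yb$ vanishes for $y$ outside a compact set independent of $z$.

For such $b$, fix $G(y)=C\sqrt{1+y^2}$ with $C>0$ so large that

$$G''(y)\ge|\partial_y^2b(z,y)|\quad\text{for all }z,y. \tag{7}$$

A running cost built from $G$ will compensate for the nonconvexity of the drift.

**Proposition 4.** *Fix a regular $b$ and points $z_1,\dots,z_d\in(0,T]\times S$. There is a constant $C_0$ and, for each large $R$, a positive measure $\mu_R$ on $B_R$ of mass at most $C_0$, with the following property.*

*Let $v^i=Jv^i_0+\mathcal K[\beta^i,\xi^i]$, $i=1,2$, be Itô fields, possibly on different probability spaces. Suppose there are $0\le\rho\in C_c^\infty(\mathbb R)$ and $\eta>0$ such that, almost surely, for all $\zeta\in B_R$,*

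$$\begin{aligned}|\xi^1(\zeta)|&\le\rho(y)&&\text{whenever }|y-v^1(\zeta)|\le\eta,\\|\xi^2(\zeta)|&\ge\rho(y)&&\text{whenever }|y-v^2(\zeta)|\le\eta.\end{aligned} \tag{8}$$

*For $\varphi\in\mathcal C$ with $\max_j\|\partial_j\varphi\|_\infty\le1$, put*

$$\Phi(v)=\varphi(v(z_1),\dots,v(z_d))+\int G(v)\,d\mu_R .$$

*Then $\mathbb E\Phi(v^1)\le\mathbb E\Phi(v^2)+C_0(\mathcal E_1+\mathcal E_2)$, where*

$$\mathcal E_i=\sup_{|x|\le R+1}|v_0^i-v_0^1|+\sup_{B_R}\mathbb E|\beta^i-b(\cdot,v^i)|+e^{-2R}\sup_{B_R}\mathbb E|v^i| .$$

It is essential that $C_0$ and $\mu_R$ do not depend on $\rho$, $\eta$, $\varphi$ or the fields, and that $C_0$ does not depend on $R$.

*Proof.* **Step 1: weights.** Put $\Lambda=\|\partial_yb\|_\infty+\|G'\|_\infty$ and $q=1+\kappa\Lambda$. Take $h$ so small that $\kappa\Lambda\le1$. Let $z_j^h\in\mathcal N$ be the node whose cell contains $z_j$. For $w\in\mathcal N$ define

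$$f_w=\#\{j:z_j^h=w\},\qquad\lambda_w=\sum_{j=1}^d\sum_{k\ge0}q^k\,\mathbf P_{z_j^h}(Z_k=w,\ k<\nu).$$

These weights satisfy

$$\lambda_w=f_w+q\sum_{z\in\mathcal N}\lambda_zP(z,w). \tag{9}$$

We claim that, with $C$ independent of $R$ and of small $h$,

$$\sum_z\kappa\lambda_z\le C,\qquad\sum_z\lambda_zP(z,\mathcal N^c)\le C,\qquad\sum_z\lambda_zP(z,\partial\mathcal N)\le Ce^{-2R}. \tag{10}$$

In both models, the time decrement of one step has Laplace transform $1-(1-e^{-\gamma h})^a$ at $\gamma>0$. Choose $\gamma$ with $\gamma^a=\Lambda+2$. For small $h$ this transform is at most $1-(\Lambda+1)\kappa$. By Markov's inequality,

$$q^k\,\mathbf P_{z_j^h}(\nu>k)\le e^{\gamma T}\big(q(1-(\Lambda+1)\kappa)\big)^k\le e^{\gamma T}(1-\kappa)^k .$$

This gives the first bound in (10). Summing (9) over $w$ gives

$$q\sum_z\lambda_zP(z,\mathcal N^c)=d+\Lambda\sum_z\kappa\lambda_z,$$

and hence the second bound. The third sum equals $\sum_j\mathbf E_{z_j^h}[q^{\nu-1};Z_\nu\in\partial\mathcal N]$. It vanishes for (Volterra). For (Heat) we have $q^{\nu-1}\le q^m\le e^{\Lambda T}$, and (3) applies.

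Choose a sequence $h\to0$ along which $\sum_z\kappa\lambda_z\delta_z$ converges weakly on $B_R$. Call the limit $\mu_R$, and work along this sequence.

**Step 2: backward recursion.** For $z\in\mathcal N$ and $y\in\mathbb R^{\mathcal N}$ put

$$A_z(y)=\sum_{w\in\mathcal N}P(z,w)y_w+\sum_{w=(t,x):\,t\le0}P(z,w)v_0^1(x).$$

This depends only on layers earlier than that of $z$. Also put $\Theta_z(x)=x+\kappa b(z,x)$ for $x\in\mathbb R$. This function is nondecreasing.

Let $\Pi^n_s$ be the semigroup of Lemma 3 with $r=c\rho$ and $E=\mathcal N_n$. We define functions $V_n$ of the coordinates in layers $1,\dots,n$. Start with $V_m(y)=\varphi(y_{z_1^h},\dots,y_{z_d^h})$. Given $V_n$, let $y$ denote the coordinates in layers before $n$, let $\mathbf x\in\mathbb R^{\mathcal N_n}$, and set

$$\begin{aligned}U_n(s;\cdot)&=\Pi^n_{t_n-s}V_n,\\ \Psi_n(y,\mathbf x)&=U_n\big(t_{n-1};y,(\Theta_z(\mathbf x_z))_{z\in\mathcal N_n}\big)+\sum_{z\in\mathcal N_n}\kappa\lambda_zG(\mathbf x_z),\\ V_{n-1}(y)&=\Psi_n\big(y,(A_z(y))_{z\in\mathcal N_n}\big).\end{aligned}$$

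In particular $V_0$ is a number. We show by backward induction that $V_n\in\mathcal C$ and

$$\|\partial_wV_n\|_\infty\le f_w+q\sum_{k>n}\sum_{z\in\mathcal N_k}\lambda_zP(z,w)\le\lambda_w . \tag{11}$$

The second inequality follows from (9), and the case $n=m$ is clear.

Suppose the claim holds for $n$. By Lemma 3, $U_n(s;\cdot)$ lies in $\mathcal C$ and obeys the same gradient bounds. All mixed second derivatives of $\Psi_n$ are nonnegative, because $\Theta_z'\ge0$. The pure second derivatives in $y$ are nonnegative too. By (7) and (11),

$$\partial^2_{\mathbf x_z}\Psi_n=(\Theta_z')^2\,\partial_z^2U_n+\kappa\big(\partial_y^2b\cdot\partial_zU_n+\lambda_zG''\big)\ge0 .$$

Thus $\Psi_n\in\mathcal C$. Since $P\ge0$, also $V_{n-1}\in\mathcal C$. Finally,

$$|\partial_{\mathbf x_z}\Psi_n|\le q\lambda_z, \tag{12}$$

and the chain rule gives (11) for $n-1$.

**Step 3: evaluation along the fields.** Fix $i\in\{1,2\}$ and apply the construction (5) to $v=v^i$. Write $Y_{<n}$ and $Y_{\le n}$ for the values of $Y$ on the corresponding layers of $\mathcal N$. For $z\in\mathcal N_n$ put

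$$y_z(s)=\Theta_z(X_z)+M_z(s),\qquad s\in[t_{n-1},t_n].$$

Both $Y_{<n}$ and $X_z$ are $\mathcal F_{t_{n-1}}$-measurable.

Let $\tau_n$ be the first $s\in[t_{n-1},t_n]$ such that $|y_z(s)-v(s,x)|\ge\eta$ for some $z\in\mathcal N_n$ and some $(s,x)\in\overline Q_z$. Set $\tau_n=t_n$ if there is no such $s$. For small $h$,

$$\{\tau_n<t_n\}\subseteq\Omega_h:=\{\Delta_h\ge\eta/2\}.$$

Let $N_n(s)=U_n(s;Y_{<n},(y_z(s))_{z\in\mathcal N_n})$. By Itô's formula, orthogonality and (4), its drift is

$$\frac{c^2}2\sum_{z\in\mathcal N_n}\Big(\overline{\xi^2}_z(s)-\rho(y_z(s))^2\Big)\partial_z^2U_n\,ds ,$$

where $\xi=\xi^i$. Its local martingale part is a true martingale, since the gradient is bounded. We have $\partial_z^2U_n\ge0$. So by (8), $N_n(\cdot\wedge\tau_n)$ is a supermartingale if $i=1$ and a submartingale if $i=2$.

At the initial time, (12) gives

$$\Big|N_n(t_{n-1})+\sum_{z\in\mathcal N_n}\kappa\lambda_zG(X_z)-V_{n-1}(Y_{<n})\Big|\le q\sum_{z\in\mathcal N_n}\lambda_z|X_z-A_z(Y)| .$$

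At the final time, $Y_z-y_z(t_n)=\kappa(\beta_z-b(z,X_z))$. Hence (11) and Lemma 3 give

$$|N_n(\tau_n)-V_n(Y_{\le n})|\le\sum_{z\in\mathcal N_n}\lambda_z\Big(\kappa|\beta_z-b(z,X_z)|+(2\Delta_h+\|\rho\|_\infty h^H)\mathbf 1_{\Omega_h}\Big).$$

Take expectations and sum over $n$. With $\Phi^i_h=V_m(Y)+\sum_{z\in\mathcal N}\kappa\lambda_zG(X_z)$, we obtain

$$\mathbb E\Phi_h^1-\mathcal R^1_h\le V_0\le\mathbb E\Phi^2_h+\mathcal R_h^2, \tag{13}$$

where

$$\mathcal R_h^i=\sum_{z\in\mathcal N}\lambda_z\,\mathbb E\Big[q|X_z-A_z(Y)|+\kappa|\beta_z-b(z,X_z)|+(2\Delta_h+\|\rho\|_\infty h^H)\mathbf 1_{\Omega_h}\Big].$$

**Step 4: the limit $h\to0$.** We bound the three terms of $\mathcal R^i_h$. For the first,

$$X_z-A_z(Y)=\sum_{w=(t,x):\,t\le0}P(z,w)(v_0^i-v_0^1)(x)+\sum_{w\in\partial\mathcal N}P(z,w)Y_w .$$

By (10) and Lemma 1, its contribution has upper limit at most

$$C\sup_{|x|\le R+1}|v_0^i-v_0^1|+Ce^{-2R}\sup_{B_R}\mathbb E|v^i|.$$

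The drift $b$ is bounded and uniformly continuous on $B_R\times\mathbb R$. So the second term has upper limit at most $C\sup_{B_R}\mathbb E|\beta^i-b(\cdot,v^i)|$.

The third term is at most $C\kappa^{-1}(2\|\Delta_h\|_2+\|\rho\|_\infty)\mathbb P(\Omega_h)^{1/2}$. This tends to zero by Lemma 1.

Thus $\limsup\mathcal R_h^i\le C_0\mathcal E_i$. Finally $\mathbb E\Phi^i_h\to\mathbb E\Phi(v^i)$, by Lemma 1 and the continuity of $\zeta\mapsto\mathbb EG(v^i(\zeta))$. The proposition now follows from (13). ∎

## 5. Uniqueness for regular drifts

Fix $y_0$ in the interior of $I$, and let $D_\varepsilon y=y_0+(1+\varepsilon)(y-y_0)$. This dilation moves the zeros of the noise coefficient out of $I$.

**Lemma 5.** *Assume (S), and let $\theta>1$ and $M<\infty$. For every sufficiently small $\varepsilon>0$ there are $0\le\rho\in C_c^\infty(\mathbb R)$ and $\eta>0$ such that*

$$\begin{aligned}\sigma(x)&\le\rho(y)&&\text{if }x\in I\cap[-M,M]\text{ and }|y-x|\le\eta,\\ \theta^H\sigma(x)&\ge\rho(y)&&\text{if }x\in I\text{ and }|y-D_\varepsilon x|\le\eta.\end{aligned}$$

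*Proof.* Let $I_M=I\cap[-M,M]$ and $\tilde\sigma=\theta^H\sigma\circ D_\varepsilon^{-1}$. The function $\tilde\sigma$ is continuous and positive on the interior $O$ of $D_\varepsilon I$, and $O\supseteq I$. We first show that $\sigma<\tilde\sigma$ on $I_M$ for small $\varepsilon$.

Let $e$ be a finite endpoint. By (2) there is $0<\delta<|y_0-e|/2$ such that $\sigma(x)<\theta^H\sigma(y)$ whenever $y\in I$, $0<|y-e|\le2\delta$, and $x$ lies between $e$ and $y$. For small $\varepsilon$, this applies to $y=D_\varepsilon^{-1}x$ for all $x\in I$ with $|x-e|\le\delta$.

The rest of $I_M$ lies in a compact subset of the interior of $I$. There $\tilde\sigma/\sigma\to\theta^H>1$ uniformly as $\varepsilon\to0$. So $\sigma<\tilde\sigma$ on $I_M$.

Choose $\delta'\in(0,1)$ with $\sigma<(1-\delta')\tilde\sigma$ on $I_M$. Choose a cutoff $0\le\chi\le1$ in $C_c(O)$ that equals one on $I_M$. A sufficiently fine mollification $\rho$ of $(1-\delta')\chi\tilde\sigma$ is supported in $O$ and satisfies

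$$\sigma<\rho\ \text{ on }I_M,\qquad\rho<\tilde\sigma\ \text{ on }\operatorname{supp}\rho .$$

These are strict inequalities between continuous functions on compact sets. They persist when the arguments on the two sides differ by at most a small $\eta$. ∎

**Proposition 6.** *Assume (S), and let $b$ be regular. Then any two $I$-valued solutions $u,u'$ of (1) with initial value $u_0$ have the same law.*

*Proof.* Fix $T$, $z_1,\dots,z_d$, $R$ and $\varphi$ as in Proposition 4. Take $\theta>1$ and $M>\max_{|x|\le R+1}|u_0(x)|$. Then take $\varepsilon,\rho,\eta$ from Lemma 5.

*The field with weaker noise.* Let $\tau=\inf\{t:\max_{|x|\le R+1}|u(t,x)|\ge M\}$ and

$$v^1=Ju_0+\mathcal K[b(\cdot,u),\mathbf 1_{\{t\le\tau\}}\sigma(u)] .$$

By locality of stochastic integrals and continuity, $v^1=u$ up to time $\tau$. After $\tau$ its noise integrand is zero. So the first line of (8) holds. By the Itô isometry and Cauchy–Schwarz,

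$$\sup_{B_R}\mathbb E|v^1-u|^2\le C_R\,\mathbb P(\tau<T)^{1/2}\to0\qquad(M\to\infty).$$

*The field with stronger noise.* Let $s_\theta(t,x)=(\theta t,\sqrt\theta\,x)$ and $v^2=D_\varepsilon(u'\circ s_\theta)$. By a change of variables, $v^2$ is an Itô field for the filtration $(\mathcal F'_{\theta t})$ and a rescaled white noise. Its data are

$$\begin{aligned}v_0^2(x)&=D_\varepsilon u_0(\sqrt\theta\,x),\\ \beta^2&=(1+\varepsilon)\,\theta^a\,b(s_\theta\,\cdot,\,u'\circ s_\theta),\\ \xi^2&=(1+\varepsilon)\,\theta^H\sigma(u'\circ s_\theta).\end{aligned}$$

Indeed, the kernel and the noise contribute the factors $\theta^{-1/2}$ and $\theta^{3/4}$ for (Heat), and $\theta^{a-1}$ and $\theta^{1/2}$ for (Volterra). By Lemma 5, the second line of (8) holds.

*Passing to the limit.* Apply Proposition 4 along a sequence with $M\to\infty$, $\theta\downarrow1$ and $\varepsilon\downarrow0$. At each stage $\varepsilon$ is chosen small enough for Lemma 5.

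By (F1), $u'$ is continuous as an $L^1(\Omega)$-valued function, so $\sup_{B_R}\mathbb E|v^2-u'|\to0$. The initial-value and drift terms in $\mathcal E_1$ and $\mathcal E_2$ therefore tend to zero. Since $u$ and $u'$ are tempered, their first absolute moments on $B_R$ are $O(e^R)$.

Write $\varphi(u)$ for $\varphi(u(z_1),\dots,u(z_d))$. We obtain

$$\mathbb E\varphi(u)+\mathbb E\!\int G(u)\,d\mu_R\le\mathbb E\varphi(u')+\mathbb E\!\int G(u')\,d\mu_R+Ce^{-R},$$

with $C$ independent of $R$. The same inequality holds with $u$ and $u'$ interchanged and $\varphi$ replaced by $0$, for the same measure $\mu_R$. Adding the two cancels the running costs:

$$\mathbb E\varphi(u)\le\mathbb E\varphi(u')+2Ce^{-R}.$$

Let $R\to\infty$. By symmetry and homogeneity, $\mathbb E\varphi(u)=\mathbb E\varphi(u')$ for every $\varphi\in\mathcal C$.

Now let $\psi\in C_c^\infty(\mathbb R^d)$, and put $\varphi_0(y)=(1+(y_1+\dots+y_d)^2)^{1/2}$. Every second partial derivative of $\varphi_0$ is strictly positive. So for large $k$, both $k\varphi_0$ and $\psi+k\varphi_0$ belong to $\mathcal C$. Hence $\mathbb E\psi(u)=\mathbb E\psi(u')$.

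The finite-dimensional distributions agree. By continuity of the paths, so do the laws. ∎

## 6. Proof of the theorem

Extend $\sigma$ by zero outside $I$. The extension is continuous. Choose Lipschitz functions $\sigma_k\to\sigma$ locally uniformly, with a common linear growth bound.

Choose nondecreasing $2$-Lipschitz maps $\chi_j:\mathbb R\to I$ with the following properties: they are constant near $\pm\infty$, they equal $e$ near each finite endpoint $e$, and they converge to the identity locally uniformly on $I$. Let $b_j(z,\cdot)$ be a sufficiently fine mollification of $b(z,\chi_j(\cdot))$. By (B):

- each $b_j$ is regular, $\partial_yb_j\le2L$, and the $b_j$ have a common linear growth bound;
- $b_j\ge0$ to the left of $I$, and $b_j\le0$ to the right of $I$;
- $b_j\to b$ locally uniformly on $\mathbb D\times I$.

Every real-valued solution $v$ with coefficients $(b_j,\sigma)$ and initial value $u_0$ is $I$-valued. This follows from Lemma 2, applied to $v-\min I$ and to $\max I-v$ when these endpoints are finite.

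**Existence.** Solve the equation with coefficients $(b_j,\sigma_k)$ by (F2), and let $k\to\infty$ using (F3). This gives a solution for $(b_j,\sigma)$. It is $I$-valued, so its law $\mathsf P_j$ is unique by Proposition 6.

Extend $b$ to $\mathbb D\times\mathbb R$ by projecting $y$ onto $I$. A second use of (F3), as $j\to\infty$, gives an $I$-valued solution for $(b,\sigma)$.

**Uniqueness.** Let $u$ be any $I$-valued solution for $(b,\sigma)$. We show that its finite-dimensional distributions are the limits of those of $\mathsf P_j$.

Fix $T$ and put $g_j=b_j(\cdot,u)-b(\cdot,u)$. By local uniform convergence and temperedness,

$$\epsilon_j:=\sup_{t\le T,\ x\in S}e^{-|x|}\,\mathbb E|g_j(t,x)|\to0 .$$

Fix $j$. On the probability space of $u$, use (F2) to solve

$$v_k=Ju_0+\mathcal K\big[b_j(\cdot,v_k),\ \sigma_k(v_k)+\sigma(u)-\sigma_k(u)\big].$$

The fields $v_k$ are tempered uniformly in $k$. The noise integrand differs from $\sigma(v_k)$ by $(\sigma_k-\sigma)(v_k)-(\sigma_k-\sigma)(u)$, which tends to zero in $L^1$ at each point. By (F3), every limit point in law solves the equation for $(b_j,\sigma)$. Hence the law of $v_k$ converges to $\mathsf P_j$.

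We now estimate $w=v_k-u$ uniformly in $k$. It solves the linear equation

$$w=\mathcal K[\mathsf a\,w+g_j,\ \mathsf s\,w].$$

Here $\mathsf a$ and $\mathsf s$ are the difference quotients of $b_j$ and $\sigma_k$ between $u$ and $v_k$, set to zero where $w=0$. They are bounded and predictable, and $\mathsf a\le2L$. By (F2), solve

$$w_\pm=\mathcal K\big[\mathsf a\,(w_\pm)^++g_j^\pm,\ \mathsf s\,(w_\pm)^+\big].$$

Lemma 2 gives $w_\pm\ge0$. So $w_+-w_-$ solves the linear equation for $w$, and $w=w_+-w_-$ by (F2).

The function $\mathsf m=\mathbb E(w_++w_-)$ therefore dominates $\mathbb E|w|$. It satisfies

$$\mathsf m\le K*(2L\,\mathsf m+\mathbb E|g_j|).$$

Use the norm $\sup_{t\le T,\,x}e^{-\gamma t-|x|}|\cdot|$. In it, convolution with $K$ has operator norm at most $\int_0^T\!\int_SK(t,x)e^{-\gamma t+|x|}\,dx\,dt$, which tends to zero as $\gamma\to\infty$. Taking $\gamma$ large gives

$$\mathbb E|v_k(t,x)-u(t,x)|\le Ce^{|x|}\epsilon_j,\qquad t\le T,$$

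with $C$ independent of $j$ and $k$.

Let $\psi$ be a bounded Lipschitz function of the values at finitely many points of $[0,T]\times S$. Letting $k\to\infty$ gives

$$\Big|\mathbb E\psi(u)-\int\psi\,d\mathsf P_j\Big|\le C_\psi\,\epsilon_j\to0 .$$

The laws $\mathsf P_j$ do not depend on $u$. Hence the law of $u$ is unique. ∎

## References

[ACPPS] E. Abi Jaber, C. Cuchiero, L. Pelizzari, S. Pulido, S. Svaluto-Ferro, Polynomial Volterra processes, *Electron. J. Probab.* 29 (2024).

[ALP] E. Abi Jaber, M. Larsson, S. Pulido, Affine Volterra processes, *Ann. Appl. Probab.* 29 (2019).

[BMP] K. Burdzy, C. Mueller, E. Perkins, Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations, *Illinois J. Math.* 54 (2010).

[CFG] J. T. Cox, K. Fleischmann, A. Greven, Comparison of interacting diffusions and an application to their ergodic theory, *Probab. Theory Related Fields* 105 (1996).

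[Haj] B. Hajek, Mean stochastic comparison of diffusions, *Z. Wahrsch. Verw. Gebiete* 68 (1985).

[Ham] Y. Hamaguchi, Weak well-posedness of stochastic Volterra equations with completely monotone kernels and non-degenerate noise, arXiv:2310.16030.

[Han] Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime, arXiv:2611.07310.

[Hu] F. Huber, Pathwise non-uniqueness of the rough CIR and the rough Heston model, arXiv:2612.01310; see also arXiv:2612.11270.

[JKM] M. Joseph, D. Khoshnevisan, C. Mueller, Strong invariance and noise-comparison principles for some parabolic stochastic PDEs, *Ann. Probab.* 45 (2017).

[JP] B. Jourdain, G. Pagès, Convex ordering for stochastic Volterra equations and their Euler schemes, *Finance Stoch.* 29 (2025).

[JXY] L. Ji, J. Xiong, X. Yang, Well-posedness of the martingale problem for super-Brownian motion with interactive branching, arXiv:2303.05832.

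[LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[LS] P.-S. Li, Z. Sun, Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion, arXiv:2612.17220.

[LXY1] P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient, arXiv:2611.26544.

[LXY2] P.-S. Li, J. Xiong, X. Yang, Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise, arXiv:2612.06210.

[MMP] C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with (3/4−ε)-Hölder diffusion coefficients, *Ann. Probab.* 42 (2014).

[MP] L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case, *Probab. Theory Related Fields* 149 (2011).

[MPS] L. Mytnik, E. Perkins, A. Sturm, On pathwise uniqueness for stochastic heat equations with non-Lipschitz coefficients, *Ann. Probab.* 34 (2006).

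[MS] L. Mytnik, T. S. Salisbury, Uniqueness for Volterra-type stochastic integral equations, arXiv:1502.05513.

[My] L. Mytnik, Weak uniqueness for the heat equation with noise, *Ann. Probab.* 26 (1998).

[Ne] E. Neuman, Pathwise nonuniqueness in the rough Heston model, arXiv:2612.02277.

[PS] D. J. Prömel, D. Scheffels, Pathwise uniqueness for singular stochastic Volterra equations with Hölder coefficients, *Stoch. Partial Differ. Equ. Anal. Comput.* (2025).

[Sh] T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, *Canad. J. Math.* 46 (1994).

[XZ] J. Xiong, J. Zheng, Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime, arXiv:2612.05782.
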